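# Faster Batch-Dynamic Connectivity Without Amortization

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a Las Vegas data structure that maintains a spanning forest of an undirected graph under batches of edge insertions and deletions. Every batch of $b$ updates takes $O(b\log^{2.73} n)$ expected work, with no amortization, and $O(\log^{2+\varepsilon} n)$ depth. The bound is new even for single sequential updates. There, the best previous non-amortized bound was $O(\log^4 n)$, achieved by Monte Carlo algorithms. We use neither sketches nor expander decompositions.

## 1 Introduction

A dynamic connectivity structure stores an undirected graph $G$ on $n$ fixed vertices and supports three operations:

- **Insert**$(u,v)$ adds the edge $(u,v)$.
- **Delete**$(u,v)$ removes the edge $(u,v)$.
- **Connected**$(u,v)$ reports whether $G$ has a path from $u$ to $v$.

The amortized complexity of the problem is nearly settled. Holm, de Lichtenberg, and Thorup [HLT01] obtained $O(\log^2 n)$ deterministic update time, and Huang et al. [HHKPT23] obtained $O(\log n(\log\log n)^2)$ expected time. The lower bound is $\Omega(\log n)$ per operation [PD06]. Acar et al. [AABD19] gave a parallel batch-dynamic algorithm with $O(\log^2 n)$ amortized work per update and $O(\log^3 n)$ depth. De Man et al. [DDKLSW24] achieved these bounds in linear space.

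In all of these algorithms, a single deletion can cost nearly as much as recomputing from scratch. Low depth does not remove the problem, since a small batch with linear work is still slow on any realistic number of processors.

The known non-amortized bounds are much weaker. Kapron, King, and Mountjoy [KKM13] used sketches to obtain $O(\log^5 n)$ worst-case time. Gibb et al. [GKKT15] and Wang [Wan15] improved this to $O(\log^4 n)$; see [DJDWBT25] for a parallel implementation of this approach. These algorithms can return wrong answers, and they assume an oblivious adversary. Meierhans and Probst Gutenberg [MP25] gave the first Las Vegas algorithm with polylogarithmic expected worst-case time. With Yeh, they extended the approach to minimum spanning trees and 2-edge connectivity [MPY26]. Both results withstand adaptive adversaries, but they inherit the polylogarithmic overheads of expander decomposition and pruning.

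We know of no non-amortized bound below $\log^4 n$, even in expectation. This raises two questions. ***How close can one get to the amortized bounds without amortizing?*** And ***can this be done for arbitrary batches, in low depth, and without errors?*** We prove the following.

**Theorem 1.1.** *Let $\alpha=2+\log_2 3$ and fix $\varepsilon>0$. A spanning forest of a graph with $n$ vertices and at most $m$ edges can be maintained so that all answers are correct and, for every fixed sequence of batches:*

1. *each batch of $b$ updates takes $O(b\log^{3-1/\alpha+\varepsilon}n)$ expected work, and $O(\log^{2+\varepsilon}n)$ depth with high probability;*
2. *each query takes $O(\log n)$ expected time;*
3. *the expected space is $O((n+m)\log^{\varepsilon}n)$.*

Since $3-1/\alpha<2.722$, the work is $O(\log^{2.73}n)$ per update. Taking $b=1$ gives a sequential algorithm with this *expected worst-case* update time, in the sense of [BFH21].

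The updates may depend on earlier query answers, because the graph determines those answers. They may not depend on the maintained forest. Our work bound holds in expectation for each batch, whereas the sketching bounds hold for every execution. We do not reach the $O(\log^2 n)$ work or the strictly linear space that [DDKLSW24] obtains with amortization.

## 2 Preliminaries

**Model.** We count work and depth on a randomized CRCW PRAM with $\Theta(\log n)$-bit words. Depth bounds hold with high probability. Logarithms are in base 2, and $n$ is sufficiently large.

We fix a large integer constant $q$. The notation $\hat O(f)$ means $O(f\cdot(\log n)^{c/q})$ for an absolute constant $c$. At the end we choose $q$ so that $c/q\le\varepsilon$.

**Definitions.** Every graph we use is a multigraph with at most $n^2$ vertices and edges, and its edges have distinct identifiers. A vertex counts as *non-isolated* if it has an incident edge that is not a loop. An edge of $G$ that is deleted and inserted again is a new edge.

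**Primitives.** Prefix sums and list ranking take linear work and $O(\log n)$ depth. A spanning forest of $s$ edges takes $O(s\log n)$ work and $O(\log n)$ depth [JáJ92]. Sorting $s$ words takes $O(s\log\log n)$ expected work and $\hat O(\log n)$ depth [MV91, AHNR95]. Dictionaries and unordered sets support batch operations in $O(1)$ expected work per item, without amortization (Appendix B).

**Euler Tours.** We store a forest in batch-parallel Euler tour trees [TDB19]. Each tree is a linear sequence, its *tour*, with one element per vertex and two *arcs* per edge. The vertices in any interval of a tour are connected by the edges whose arcs lie in that interval.

The *key* of an element consists of the identifier of the first element of its tour and its own position in the tour. A key is computed in $O(\log n)$ expected time. A batch of $b$ links and cuts takes $O(b\log n)$ expected work and $O(\log n)$ depth. It splits the affected tours into $O(b)$ *pieces*, and concatenates them with $O(b)$ new elements.

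## 3 Technical Overview

**Storing Edges with Witnesses.** A non-forest edge can be ignored while some other path joins its endpoints. We keep such edges in $O(\log n)$ static *blocks* of geometrically increasing size. When a deletion destroys the witness of a stored edge, the edge is *released* and treated as a new insertion.

The block hierarchy goes back to Henzinger and King [HK01]. The release rule is described by Meierhans and Probst Gutenberg [MP25], for witnesses of low maximum congestion. They note that no near-linear-time construction of such witnesses is known. We need only that each fixed edge has low *expected* congestion. Section 4 achieves this with a variant of Baswana–Sen clustering [BS07].

This scheme pays three logarithmic factors. A deletion affects $\log n$ blocks, it releases about $\log n$ edges from each, and every released edge passes through $\log n$ blocks. The middle factor is inherent to explicit witnesses, since a graph may have girth $\Omega(\log n)$.

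**Stopping Early.** With congestion about $z$, the clustering reduces the number of vertices by a factor $2^z$. We stop at $z\ll\log n$ and pass the resulting dense graph to a *certifier*. The certifier releases a random sample $H$ together with all edges between components of $H$. Related certificates are used for minimum spanning trees [KKT95] and amortized decremental connectivity [Tho99, AKLPRT23]. We choose the sampling *rate* at random too. Russo's formula then shows that every individual deletion releases at most two edges in expectation.

**Finding the Released Edges.** The main difficulty is to list these edges without scanning the components of $H$. Section 6 does this with a *ladder* of $O(k)$ levels, where $k=\Theta(\log n/z)$. Each level contracts its graph at a doubly exponential rate, as in [ASSWZ18]. We maintain this contraction so that inserting an edge never changes the status of another edge. Changes therefore add up across the levels and do not multiply.

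A deletion costs about $k^\alpha$ in the ladder. Setting $k^\alpha=\log n$ makes the total cost of an update about $z\log^2 n\approx\log^{3-1/\alpha}n$.

## 4 Blocks

### 4.1 Routing with Low Expected Congestion

The procedure **Route**$(\Gamma,r,g)$ classifies each edge of a multigraph $\Gamma$ as *returned*, *closed*, or *forwarded*. Closed and forwarded edges receive a *support*, which is a set of other edges.

Loops are closed with empty support. All other edges start *alive*. An alive edge $f=(x,y)$ carries a walk $W(f,x)$ from $x$ and a walk $W(f,y)$ from $y$, both initially of length zero. The *offer of $f$ at $x$* is the last vertex of $W(f,y)$. We order edges by identifier and perform $r$ rounds of the following steps.

1. At each vertex $x$, group the alive edges by their offers. Close each edge $f=(x,y)$ that has a predecessor $f'=(x,y')$ in its group, and call $f'$ its *partner*. The support of $f$ is $\{f'\}\cup W(f',y')\cup W(f,y)$, which connects $x$ to $y$. If $f$ qualifies at both ends, use either one.
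2. Sample every vertex independently with probability $1/g$. An edge that survived Step 1 is a *pick at $x$* if its offer at $x$ is sampled.
3. Return all picks. Also return every surviving edge that has no earlier pick at one of its ends.
4. For each remaining edge $f$ and each end $x$, let $e=(x,y')$ be the latest earlier pick at $x$. Replace $W(f,x)$ by $e$ followed by $W(e,y')$.

The edges alive after round $r$ are forwarded. The support of a forwarded edge is the union of its two walks, and its *image* is an edge joining their last vertices. Every walk consists of returned edges.

**Lemma 4.1.** *Let $\Gamma$ have at most $M$ edges and $N$ non-isolated vertices. In expectation:*

- *(a) at most $2rM/g+rgN$ edges are returned;*
- *(b) the images have at most $N/g^r$ distinct endpoints;*
- *(c) any fixed edge lies in the supports of at most $2r$ forwarded edges and at most $2r^2$ closed edges.*

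Proofs not given in the body appear in the appendices.

### 4.2 Building and Updating a Block

**Definition 4.2 (Certifier).** A *certifier* maintains, for a multigraph $K$ under deletions, a subgraph $C$ with the same components. Edges leave $C$ only when they are deleted. It is a *$(z,T)$-certifier* if the following hold in expectation whenever $K$ starts with at most $M$ edges and $N$ non-isolated vertices, and the deletions are fixed in advance.

- Initially $|C|\le(M+2^zN)/32$, and preprocessing takes $\hat O(M+2^zN)$ work.
- A batch of $d$ deletions adds at most $2d$ edges to $C$ and takes $O(dT)$ work.

We also require depth $\hat O(\log n)$ for computing the initial $C$, and depth $\hat O(\log^2 n)$ for the remaining preprocessing and for each batch.

Fix a $(z,T)$-certifier with $1\le z=O(\log n)$ and $T\ge 1$. Set
$$r=2\lceil z^{1/q}\rceil,\qquad g_0=48qr,\qquad g_{s+1}=g_s^{\,r/2}.$$
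Then $r$ and $g_0$ are $\hat O(1)$, and $g_q\ge2^z$, and $(2r+1)^q=O(z)$.

**Build.** The input is a set of $M$ non-forest edges, each with both endpoints in one tree of the current forest. The keys of the endpoints are given. The current forest and its tours are the block's *snapshot*; we do not copy them.

Sort the $2M$ endpoints by key. Within each tour, divide them into consecutive *groups* of between $2g_0^2$ and $4g_0^2$ endpoints. A tour with fewer than $2g_0^2$ endpoints forms one group. The *span* of a group is the interval from its first key to its last. Replacing each endpoint by its group gives a multigraph $\Gamma_0$.

For $s=0,\dots,q-1$, run Route$(\Gamma_s,r,g_s)$ and let $\Gamma_{s+1}$ consist of the images. Write $f^s$ for the copy of the input edge $f$ in $\Gamma_s$, if there is one. Start a certifier on $\Gamma_q$.

The block *returns* every edge that has a returned copy or a copy in the initial certificate. It *stores* the others.

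**Strike $e^s$.** If $e^s$ has already been struck, do nothing. Otherwise release $e$ if it is stored, and continue as follows.

- If $s<q$, strike $e^{s+1}$ if it exists. For every $f^s$ whose support contains $e^s$, strike $f^{s+1}$ if $f^s$ is forwarded. If $f^s$ is closed, release $f$ if it is stored.
- If $s=q$, delete $e^q$ from the certifier. Release every stored edge whose copy enters the certificate.

A batch of strikes is processed in increasing order of $s$.

**Delete $e$.** If $e$ is an input edge, strike $e^0$. If $e$ belongs to the snapshot, find the at most two groups whose spans contain an arc of $e$. Strike all edges of $\Gamma_0$ incident to these groups.

**Lemma 4.3.** *Let $A$ consist of the undeleted snapshot edges and the undeleted input edges that are not stored. The endpoints of every stored edge are connected in $A$.*

**Lemma 4.4.** *In expectation, building a block takes $\hat O(M)$ work and returns at most $M/8$ edges. For a fixed deletion sequence, a batch of $b$ deletions releases $\hat O(bz)$ edges and takes $\hat O(bzT+b\log n)$ work in expectation, given the snapshot keys of the deleted arcs.*

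*Proof.* Let $N_s$ be the number of non-isolated vertices of $\Gamma_s$. A tour with a single group produces only loops, so $N_0\le M/g_0^2$. By Lemma 4.1(b), $\mathbb E N_s\le M/g_s^2$ for all $s$.

By Lemma 4.1(a), each call to Route returns at most $3rM/g_s\le M/(16q)$ edges in expectation. Since $\mathbb E N_q\le M/2^z$, the initial certificate has expected size at most $M/16$, and the certifier is built in $\hat O(M)$ work. Each round of Route takes a constant number of sorts. Supports have size $O(r)$, so we store them, and their inverse lists, explicitly.

A deletion strikes $\hat O(1)$ edges of $\Gamma_0$. The set struck in $\Gamma_s$ depends only on the deletions and on the earlier calls to Route. Thus Lemma 4.1(c) applies at every stage, and the expected number of strikes grows by a factor of at most $2r+1$ per stage. This gives $\hat O(bz)$ strikes in total.

In expectation, each strike releases at most $2r^2$ other edges if $s<q$, and at most two if $s=q$. The deletions passed to the certifier are independent of its coins, so each costs $O(T)$. ∎

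## 5 Parallel Batch-Dynamic Updates

We maintain a spanning forest $F$, a *buffer* of edges, and blocks $X_0,\dots,X_J$, where $J\le 2\log n+1$. By Lemma 4.4, there is a value $\lambda=\hat O(z\log n)$ such that a batch of $b$ updates inserts or releases at most $\lambda b$ edges in expectation. We take the least $J\ge0$ with $\lambda2^J\ge m$.

A *clock* $c$ starts at a uniformly random integer in $[0,2^J)$. To initialize, compute $F$, put the other edges in the buffer, and run Step 4 below with $v=J$.

**Algorithm 1: BatchUpdate** ($b$ updates)

1. Apply the deletions to all blocks. Put the released edges and the inserted edges in the buffer. Remove the deleted edges from $F$ and the buffer.
2. Compute a spanning forest of the buffer with the trees of $F$ contracted. Move its edges to $F$.
3. Let $v\le J$ be largest such that $(c,c+b]$ contains a multiple of $2^v$. Set $c\gets c+b$.
4. Gather the buffer and all edges stored in $X_0,\dots,X_v$, and build a new $X_v$ from them. For $j=v-1,\dots,0$, build $X_j$ from the edges returned by $X_{j+1}$. The edges returned by $X_0$ form the new buffer.

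A query compares the tours of its two vertices.

**Invariant 5.1.** *Every edge is in $F$, in the buffer, or stored in one block. An undeleted input edge of $X_j$ that $X_j$ does not store is in $F$, in the buffer, or stored in some $X_i$ with $i<j$.*

**Correctness.** The invariant holds because an edge enters a block of index at least $j$ only when $X_j$ is rebuilt. Edges leave $F$ only by deletion, so every undeleted snapshot edge is still in $F$.

Consider the state after Step 1. By Lemma 4.3 and induction on $j$, the endpoints of every edge stored in $X_j$ are connected by $F$ and the buffer. Step 2 therefore makes $F$ a spanning forest of $G$, for every outcome of the coins.

**Lemma 5.2.** *For every initial clock value, each build of $X_j$ has expected input size at most $4\lambda2^j$.*

*Proof.* We use induction over the builds. For $j=J$, the input has at most $m\le\lambda2^J$ edges. For $j<v$, Lemma 4.4 gives the stronger bound $4\lambda2^{j+1}/8=\lambda2^j$.

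Suppose $j=v<J$. The interval $(c,c+b]$ contains an odd multiple of $2^j$ and no multiple of $2^{j+1}$, so $b<2^{j+1}$. The previous build of $X_j$ was part of a larger rebuild or of the initialization. Its expected input size was therefore at most $\lambda2^j$.

Every gathered edge was in that input, or has been inserted or released since. Fewer than $2^j+b\le3\cdot2^j$ updates have occurred in that time. They contribute at most $3\lambda2^j$ edges in expectation. ∎

We cannot afford an Euler tour query for every gathered edge. We translate the old keys in bulk.

**Lemma 5.3.** *We can find the keys of the deleted arcs in all snapshots, and the current keys of the endpoints gathered from blocks. This takes $O(b\log^2 n)$ expected work plus $\hat O(1)$ per gathered edge, and $\hat O(\log^2 n)$ depth.*

**Cost Analysis.** Step 1 takes $\hat O(b\log n\,(zT+\log n))$ expected work. The buffer holds $O(\lambda b)$ edges in expectation. Step 2 and the computation of their keys therefore cost $O(\lambda b\log n)$.

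Block $X_j$ is rebuilt with probability at most $b/2^j$, and this event depends only on the clock. By Lemma 5.2, Step 4 has expected work
$$\sum_{j\le J} \frac b{2^j}\cdot\hat O(\lambda2^j)=\hat O(\lambda b\log n).$$

The memory of a block is bounded by the work spent on it. If $T=\hat O(\log n)$, this is $\hat O(\lambda2^j)$ in expectation for $X_j$, for every clock value. The sum above then covers discarding the old blocks as well, and all blocks together occupy $\hat O(m)$ expected space.

Step 1 treats the blocks in parallel. In Step 4, each block determines its returned edges in $\hat O(\log n)$ depth. All certifiers then finish their preprocessing in parallel. We have proved the following.

**Theorem 5.4.** *Given a $(z,T)$-certifier with $T=\hat O(\log n)$, Algorithm 1 processes each batch in $\hat O(bz\log^2 n)$ expected work and $\hat O(\log^2 n)$ depth. On a graph with $N$ vertices and at most $m$ edges, it uses $\hat O(N+m)$ expected space and $\hat O((N+m)\log n)$ expected preprocessing work.*

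Letting $C$ contain all non-loop edges gives a $(2\log n+5,\,1)$-certifier. With this choice, Theorem 5.4 gives $\hat O(\log^3 n)$ work per update. We call this the *basic structure*, and use it inside a faster certifier.

## 6 A Fast Certifier

Set
$$k=\lceil(\log n)^{1/\alpha}\rceil,\qquad B=2^{\lceil(\log n)/k\rceil},\qquad \sigma=\lceil\log k\rceil .$$
Then $B^k\ge n$, and $B$ exceeds every fixed power of $\log n$. We discard the loops and isolated vertices of the input graph $K$.

### 6.1 The Certificate

Choose $p$ uniformly from $[B^{-10},2B^{-10}]$. Let $H$ contain each edge of $K$ independently with probability $p$. The sample is drawn once, and afterwards it only loses deleted edges. The certificate $C$ consists of $H$ and all edges of $K$ joining different components of $H$. It has the same components as $K$.

**Lemma 6.1.** *Initially $\mathbb E|C|\le2M/B^{10}+B^{10}N$. Each deletion adds at most two edges to $C$ in expectation.*

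*Proof.* The first claim is the sampling lemma of [KKT95]. Reveal the edges one at a time, and count those that join different components of the sample revealed so far. Each is sampled with probability $p$, and fewer than $N$ of them are sampled. Their expected number is thus at most $N/p$. They include all edges between components of $H$.

Now let $e=(u,v)$ be deleted. Let $\theta(p)$ be the probability, at rate $p$, that $u$ and $v$ are connected in $H-e$. An edge $f\neq e$ is *pivotal* if this event holds when $f$ is sampled and fails when it is not. Russo's formula [Rus81] states that $\theta'(p)=\sum_f\Pr[f\text{ is pivotal}]$.

If $f$ enters $C$, then $e$ is a bridge of $H$ and $f$ joins its two sides. So $e\in H$ and $f$ is pivotal, and these two events are independent given $p$. With $p_0=B^{-10}$, the expected number of new edges is at most
$$\frac1{p_0}\int_{p_0}^{2p_0}p\,\theta'(p)\,dp\;\le\;2\bigl(\theta(2p_0)-\theta(p_0)\bigr)\;\le\;2.\qquad∎$$

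The bound for a batch follows by ordering its deletions arbitrarily.

### 6.2 Reducers

A *reducer* holds a multigraph $K_0$ under batch insertions and deletions. It *exposes* a small set of edges. Given the exposed edges that cross a vertex partition, it can find all edges that cross it.

The reducer maintains graphs $K_0,\dots,K_\sigma$. Let $\gamma_s=B^{3\cdot2^s}$. At step $s<\sigma$, each vertex is independently a *center* with probability $1/\gamma_s$. There are no centers at step $\sigma$. The following rules apply to $K_s$.

- Loops are ignored. One edge from each class of parallel edges is *kept*. It stays kept until it leaves $K_s$, and then another member of its class takes over.
- Kept edges are ordered by the time at which they became kept.
- Let $f$ be a kept edge with no center endpoint. Its *guide* at an endpoint $x$ is the latest earlier kept edge that joins $x$ to a center.
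- If $f$ has a guide at both endpoints, it has a copy in $K_{s+1}$ joining the two centers. Every other kept edge is exposed.

An edge of $K_0$ is exposed if one of its copies is. When an edge loses a guide, its copy is deleted from $K_{s+1}$. A new copy is inserted if the edge still has a guide at both ends.

Every batch entering a step is first sorted by identifier. The history of $K_s$ and of its kept edges is therefore determined by the input sets and the coins of the earlier steps.

**Lemma 6.2.** *Suppose that the updates are independent of the reducer's coins. The following hold in expectation.*

- *(a) If $K_0$ has $M$ edges and $N$ non-isolated vertices, at most $4M/B^3+(\sigma+1)B^3N$ edges are exposed.*
- *(b) A batch of $a$ insertions and $d$ deletions takes $\hat O(a+3^\sigma d)$ work. Apart from the inserted edges, $O(3^\sigma d)$ edges become exposed.*

**Lemma 6.3.** *Suppose that the updates and a vertex coloring are independent of the reducer's coins, and that $K_0$ has $x$ bichromatic edges. Given the bichromatic exposed edges, a search finds all $x$ of them. It takes $O(\sigma)$ parallel rounds, and $\hat O(3^\sigma x)$ expected operations and color lookups.*

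### 6.3 The Ladder

**Nodes.** We maintain a spanning forest of $H$ with the basic structure, and build a skip list over its tours. Each tour element receives an independent height, which is at least $j$ with probability $B^{-j}$.

For $0\le j<3k$, cut each tour before every element of height at least $j$. The resulting intervals are the *nodes* of height $j$. The nodes of height $3k$ are the whole tours, called *roots*. Each node points to the node one height above that contains it. Thus its root is found in $O(k)$ time.

**Lemma 6.4.** *Except with probability $n^{-\omega(1)}$, every node always has at most $B^2$ children. Each link or cut replaces $O(k)$ nodes of positive height by new nodes, using $O(kB^2\log n)$ expected work. A batch takes $\hat O(k\log n)$ depth.*

**Levels.** The ladder has levels $0,\dots,h$, where $h=2k+2$. Level $h$ is a plain set of edges. Every other level keeps its edges in its own reducer.

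**Invariant 6.5.** *Level $0$ contains exactly the edges outside $C$. For $i<h$, level $i+1$ is a subset of level $i$ and contains every edge exposed at level $i$.*

We do not remove an edge from level $i+1$ when it stops being exposed at level $i$. Doing so would turn each change into a deletion, and the changes would multiply across levels. We remove such edges in bulk by periodic resets.

The vertices of each reducer are nodes. At level $0$, an endpoint is assigned to its own tour element. A batch of edges is inserted at level $i$, for $0<i<h$, in two phases.

First, each endpoint independently, with probability $B^{-8}$, *marks* its element and all ancestors of that element. Marks are specific to level $i$, and new nodes are unmarked.

Second, each endpoint is assigned to a node by the first rule that applies:

1. to its root, if the root is unmarked;
2. to its own element, if that is marked;
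3. to an unmarked node containing it whose parent is marked.

Given the list of ancestors, binary search finds a node for Rule 3 in $O(\log k)$ time.

**Updates.** Level $i\ge1$ has *period* $P_i=B^{h-i}$. The ladder has its own clock $c$, which starts uniformly in $[0,P_1)$. To *reset* level $i$, discard its edges, marks, and coins, and insert the edges exposed at level $i-1$.

The procedure **Sweep**$(D)$ visits the levels $i=0,\dots,h$ in order. At level $i$ it deletes the edges of $D$ that are present. It deletes and reinserts every other edge assigned to a replaced node. If $i>0$, it also inserts the newly exposed edges of level $i-1$ that are not yet present.

**Algorithm 2: CertifierDelete** ($d$ edges $D$)

1. Delete $D\cap H$ from the basic structure and update the nodes. Remove $D$ from $C$.
2. Run Sweep$(D)$.
3. Color each node by its root. Scan level $h$ for bichromatic edges. For $i=h-1,\dots,0$, find the bichromatic edges of level $i$ by Lemma 6.3. Let $R$ be those of level $0$.
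4. Add $R$ to $C$ and run Sweep$(R)$.
5. For $i=1,\dots,h$, reset level $i$ if $(c,c+d]$ contains a multiple of $P_i$. Set $c\gets c+d$.

**Correctness.** After Step 2, each level contains the exposed edges of the previous one. Each search in Step 3 thus receives its complete input. Hence $R$ is exactly the set of edges outside $C$ that join different components of $H$. A reset of one level is accompanied by resets of all higher levels, so Invariant 6.5 holds at the end.

**Independence.** The set $R$ is computed using all the reducers, but it is determined by $H$ and the deletions. Step 3 modifies nothing. The inputs to level $i$, and the coloring, are therefore determined by:

- the deletions and $H$;
- the coins of the basic structure, the heights, and the marking coins of levels at most $i$;
- the clock and the reducers below level $i$.

None of these depends on the coins of reducer $i$. Lemmas 6.2 and 6.3 apply to every level, even after fixing the clock.

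### 6.4 Cost Analysis

All counts below are polynomial in $n$ in every execution. Events of probability $n^{-\omega(1)}$ thus make a negligible contribution to their expectations, and we omit it.

**Lemma 6.6.** *There is $\mu=O(k3^\sigma)$ such that, for every initial clock value, the two sweeps of a batch insert at most $\mu d$ edges in expectation. Here an edge counts once per sweep, regardless of how many levels it enters.*

*Proof.* A node of positive height receives endpoints only while it is unmarked. Each endpoint arriving below it marks it with probability $B^{-8}$. So it receives at most $B^9$ endpoints per level, except with probability at most $e^{-B}$.

We have $\mathbb E|D\cap H|\le2d/B^{10}$, and each edge of $D\cap H$ causes at most one cut and one link. By Lemma 6.4, the expected number of reinsertions over all levels is $O(k^2d/B)=O(d)$. Also $\mathbb E|R|\le2d$ by Lemma 6.1. Each level therefore undergoes $O(d)$ deletions in expectation.

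Consider the lowest level $i$ at which a sweep inserts a given edge. Either this is a reinsertion, or the edge became exposed at level $i-1$ without being inserted there. By Lemma 6.2(b), the second case covers $O(3^\sigma d)$ edges per level in expectation. Sum over the $O(k)$ levels. ∎

**Lemma 6.7.** *Fix the initial clock value and a level $i\ge1$. Between batches, in expectation, level $i-1$ exposes at most $2\mu P_i/B$ edges, and level $i$ has received at most $2\mu P_i$ insertions during and after its last reset.*

*Proof.* We use induction on $i$. Level $0$ exposes at most $n^2\le P_1/B$ edges.

Assume the first claim for $i$. The last reset of level $i$ inserted at most $2\mu P_i/B$ edges in expectation. Fewer than $P_i$ deletions have occurred since, and they caused at most $\mu P_i$ further insertions. This proves the second claim.

Let $i<h$, and let $m_i\le2\mu P_i$ be this expected number of insertions. The two ends of an edge are assigned together, and between batches they lie in one tree. So an edge assigned to a root is a loop.

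Every other assigned node was marked, or was a child of a marked node, at the time of assignment. The expected number of non-isolated vertices is therefore $O(m_iB^{-8}\cdot kB^2)$. By Lemma 6.2(a), the expected number of exposed edges is
$$\frac{4m_i}{B^3}+O\!\left(\frac{\sigma km_i}{B^3}\right)\le\frac{m_i}{B^2}\le\frac{2\mu P_{i+1}}B.\qquad∎$$

**Theorem 6.8.** *The ladder is a $(z,T)$-certifier with $z=11\log B$ and $T=\hat O(\log n)$.*

*Proof.* Lemma 6.1 gives the bounds on $C$. We bound the expected work of each part of Algorithm 2.

*Step 1.* Each edge of $D\cap H$ costs $\hat O(\log^3 n+kB^2\log n)$. The expected total is $O(d)$.

*Sweeps.* We compute the ancestors of an inserted edge once per sweep, in $O(k)$ time. The edge then costs $\hat O(1)$ at each of $O(k)$ levels. The deletions cost $\hat O(k3^\sigma d)$ in total. So the sweeps cost $\hat O(k\mu d)$.

*Step 3.* Since $P_h=1$, level $h$ holds $O(\mu d)$ edges in expectation. Each lower level has at most $|R|$ bichromatic edges. A color lookup costs $O(k)$. The total is $\hat O(k\mu d+k^23^\sigma d)$.

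*Step 5.* Level $i$ is reset with probability at most $\min(1,d/P_i)$, and this depends only on the clock. By Lemmas 6.6 and 6.7, discarding and refilling it costs $\hat O(\mu P_i+\mu d+k\mu P_i/B)$. Each level thus contributes $\hat O(\mu d)$.

Altogether, the work per deletion is $\hat O(k^23^\sigma)=\hat O(k^\alpha)=\hat O(\log n)$.

For preprocessing, we sample $H$ and compute $C$ with one static spanning forest computation. We then build the basic structure, the nodes, and level $0$, and reset all other levels in order. By Lemma 6.2(a), $O(M/B^3+\sigma B^3N)$ edges reach level $1$ in expectation, and each costs $\hat O(k^2)$. The total is $\hat O(M+B^4N)$.

The basic structure has depth $\hat O(\log^2 n)$. Everything else uses $O(k\sigma)$ rounds of depth $\hat O(\log n)$. ∎

**Proof of Theorem 1.1.** Apply Theorem 5.4 with the certifier of Theorem 6.8. Since $z=O(\log^{1-1/\alpha}n)$, each batch takes $\hat O(b\log^{3-1/\alpha}n)$ expected work. The depth is $\hat O(\log^2 n)$ and the expected space is $\hat O(n+m)$. Choose $q$ large enough in terms of $\varepsilon$. ∎

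## 7 Conclusion

Connectivity can be maintained without errors or amortization in $O(\log^{2.73}n)$ expected work per update, for batches of any size and in polylogarithmic depth. Theorem 5.4 isolates one route to a better bound: a certifier with $z=\hat O(1)$ and $T=\hat O(\log n)$ would give $O(\log^{2+\varepsilon}n)$. We leave open whether our bound can be achieved with high probability, or against an adversary who sees the forest. Deterministic polylogarithmic worst-case time also remains open.

## A Deferred Proofs

### A.1 Properties of Blocks

**Proof of Lemma 4.1.** After Step 1 of a round, the surviving edges at a vertex have distinct offers. They are therefore picks at that vertex independently, each with probability $1/g$.

(a) In one round, an edge is a pick at one of its ends with probability at most $2/g$. At each vertex, fewer than $g$ edges precede the first pick in expectation. Sum over the $r$ rounds.

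(b) A vertex ends a walk after round $\ell$ only if it ended a walk before that round and was sampled in it. So the endpoints of the images are non-isolated vertices that were sampled in all $r$ rounds.

(c) Condition on the history before the sampling in round $\ell$, and fix a surviving edge $f$ at $x$. The $j$-th later survivor at $x$ receives a walk beginning with $f$ only if $f$ is a pick at $x$ and the next $j$ survivors are not. The expected number of such walks is at most
$$\frac1g\sum_{j\ge1}\Bigl(1-\frac1g\Bigr)^j\le1.\tag{1}$$
Thus each existing walk has at most one extension in expectation, and each edge begins at most two new walks in expectation.

Fix an edge $e$. Let $w_\ell$ be the expected number of walks that contain $e$ and belong to edges alive after round $\ell$. Then $w_0=0$ and $w_\ell\le w_{\ell-1}+2$, so $w_\ell\le2\ell$. This proves the bound for forwarded edges.

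In round $\ell$, each walk enters at most two supports of closed edges: that of its own edge and that of the successor. Also, $e$ is the partner of at most two edges. The total is at most $\sum_{\ell=1}^r(2w_{\ell-1}+2)\le2r^2$. ∎

**Proof of Lemma 4.3.** The vertices of every $\Gamma_s$ are groups. We prove two claims about an unstruck copy $f^s$.

*(i) The edge $f$ is undeleted, and each endpoint of $f$ is connected in $A$ to all vertices of the group at the corresponding end of $f^s$.*

For $s=0$, the spans of both groups contain no deleted arc. If $f^{s+1}$ is unstruck, then so are $f^s$ and the picks in its support. These picks are returned and undeleted, so they are in $A$. By induction, each connects its two end groups. Following the two walks proves the claim for $f^{s+1}$.

*(ii) The end groups of $f^s$ are connected in $A$.*

If $f$ is not stored, then $f\in A$ and the claim follows from (i). For stored edges we use downward induction on $s$.

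For $s=q$, the end groups are joined by a path in the certificate. The edges of that path are unstruck and not stored, so each connects its end groups.

For $s<q$, no copy of $f$ and no member of its support is struck, since $f$ is stored. If $f^s$ is forwarded, apply (ii) to $f^{s+1}$ and to the picks in the support. If $f^s$ is a loop, there is nothing to prove.

Otherwise the support of $f^s$ connects its ends, and consists of picks and the partner. The partner is not closed, or is closed in a later round, or is closed in the same round and has a smaller identifier. An inner induction in this order completes the proof of (ii).

Applying (i) and (ii) to $f^0$ proves the lemma. ∎

### A.2 Properties of Reducers

The kept edges at a vertex of $K_s$ lead to distinct neighbors, and their order is independent of the centers of step $s$. The calculation (1) therefore gives:

> (2) A fixed edge of $K_s$ guides at most two edges in expectation.

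**Proof of Lemma 6.2.** (a) Let $N_s$ be the number of non-isolated vertices of $K_s$. Then $\mathbb EN_{s+1}\le\mathbb EN_s/\gamma_s$ and $\gamma_{s+1}=\gamma_s^2$. Hence $\gamma_s\,\mathbb EN_s\le B^3N$ for every $s$.

At step $s<\sigma$, at most $2M/\gamma_s$ kept edges have a center endpoint in expectation. At each vertex, fewer than $\gamma_s$ kept edges in expectation precede the first edge to a center. At step $\sigma$, at most $\gamma_\sigma N_\sigma$ edges are kept, because $\gamma_\sigma\ge n^3$. Summing over the steps proves (a).

(b) Let $K_s$ receive $a_s$ insertions and $d_s$ deletions, and let $u_s$ kept edges lose a guide. At most $a_s+d_s$ edges become kept. They come last in the order, so they change no existing guide. Hence
$$d_{s+1}\le d_s+u_s,\qquad a_{s+1}\le a_s+d_s+u_s .$$
By (2), $\mathbb Eu_s\le2\,\mathbb Ed_s$, so $\mathbb Ed_s\le3^sd$.

An edge that was not inserted can become exposed only if one of its copies loses a guide or takes over a class. There are at most $\sum_s(d_s+u_s)$ such edges, which is $O(3^\sigma d)$ in expectation.

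To implement a step, store each parallel class as a set. Each non-center vertex keeps a linked list of its kept edges to centers, with a dummy entry at the front. Each entry holds the set of edges it guides there; the dummy holds those without a guide. New entries are appended. Deleted entries are spliced out by list ranking, and their sets move to the preceding surviving entry. Including sorting, the step takes $\hat O(a_s+d_s+u_s)$ work and $\hat O(\log n)$ depth. ∎

**Proof of Lemma 6.3.** To *inspect* an edge, look up the colors at the ends of all its copies. For each copy that is kept and bichromatic, schedule the members of its parallel class and the edges it guides. Start from the bichromatic exposed edges, and inspect every scheduled edge once.

If an edge has no bichromatic guide at any step, then all its copies have the same pair of end colors. We use this fact twice.

First, every edge that is a bichromatic guide at step $s$ is inspected. Use induction on $s$. Such an edge is exposed, and its last copy is in $K_s$. If it has a bichromatic guide at an earlier step, that guide schedules it. Otherwise it is bichromatic in $K_0$, so it is in the starting set.

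Second, every edge $f$ with a kept bichromatic copy in $K_s$ is inspected. Use downward induction on $s$. By the first claim, we may assume that $f$ has no bichromatic guide. Then all its copies are bichromatic. If its last copy is exposed, $f$ is in the starting set. Otherwise its last copy is a non-kept edge of some $K_t$ with $t>s$. The kept member of that class is inspected by induction, and it schedules $f$.

Taking $s=0$ shows that every bichromatic class of $K_0$ is found, for every outcome of the coins. The two inductions also bound the number of rounds by $O(\sigma)$.

Let $x_s$ be the number of bichromatic edges of $K_s$, and let $y_s$ be the number of edges with a bichromatic guide at step $s$. Then $x_{s+1}\le x_s+y_s$. By (2), $\mathbb Ey_s\le2\,\mathbb Ex_s$. The search schedules $O(\sum_s(x_s+y_s))$ edges, which is $O(3^\sigma x)$ in expectation. Each inspection uses $O(\sigma)$ color lookups. ∎

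## B Additional Implementation Details

**Dictionaries and Sets.** We use hash tables with chaining and fully random hash functions. Choose $\tau$ uniformly in $[1,2]$, and resize a table whenever its size crosses a value $\tau2^j$. For a table of size $s$, a batch of $b$ operations causes a resize with probability $O(b/s)$. The expected work is thus $O(b)$ for every batch.

A family of unordered sets is stored in one dictionary, indexed by set and position. A batch deletion fills the vacated positions with the last surviving items.

**Proof of Lemma 5.3.** Suppose that two states of $F$ are separated by $t$ updates, and hence by $O(t)$ links and cuts. Their *key map* lists the $O(t)$ pieces of the affected tours, each with its old and new range of keys. It also lists the created and destroyed elements. Unaffected tours keep their keys.

A key is translated in either direction by binary search. Many keys are translated at once by sorting them together with the piece boundaries. Two consecutive maps are composed by splitting the pieces of each at the boundaries of the other. This takes $O(\log n)$ work per piece and $\hat O(\log n)$ depth.

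For $j\ge1$, we keep the map $\phi_j$ from the snapshot of $X_j$ to that of $X_{j-1}$. The snapshot of $X_0$ is the forest just before the current batch. We find the deleted arcs in that forest and apply $\phi_1^{-1},\phi_2^{-1},\dots$ in turn. An arc is dropped once it no longer exists. This costs $O(b\log^2 n)$.

Let $\psi_0$ be the map of the current batch. Compute $\psi_j=\psi_{j-1}\circ\phi_j$ for $1\le j\le\min(v+1,J)$. Fewer than $2^j$ updates lie between the last build of $X_j$ and the current batch, so $\psi_j$ has $O(2^j+b)$ pieces. It is computed with probability at most $\min(1,2b/2^j)$. The expected work is therefore $O(b\log n)$ for each $j$.

The map $\psi_j$ translates the endpoints gathered from $X_j$. Finally, set $\phi_1,\dots,\phi_v$ to the identity, and set $\phi_{v+1}=\psi_{v+1}$ if $v<J$. ∎

**Proof of Lemma 6.4.** The heights are independent of the tours. Consider a node of height $j$ with $0<j<3k$. Each child after the first begins with an element of height exactly $j-1$. An element of height at least $j-1$ has larger height with probability $1/B$. So more than $B^2$ children occur with probability at most $e^{-B}$.

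The expected number of elements of height at least $3k-1$ is below one, so a Chernoff bound handles the roots. There are at most $n^2$ batches, and a union bound proves the first claim.

After a batch, replace the proper ancestors of the destroyed elements and of the two ends of each piece. Every other node of an affected tour lies strictly inside a piece and keeps its boundaries.

Rebuild one height at a time, from the bottom. Collect the nodes of the previous height that have no parent, and sort them by the keys of their first elements. Then cut the sequence at tour starts and at elements of sufficient height. This involves $O(B^2)$ nodes per height for each link or cut, and each costs $O(\log n)$. ∎
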